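\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\CC}{\mathscr C_\infty}
\newcommand{\GG}{\mathscr G}
\newcommand{\FF}{\mathscr F}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\1}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Quenched invariance principle without elliptic regularity]
{Quenched invariance principle on percolation clusters without elliptic regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that, in every dimension $d\ge2$ and for almost every
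supercritical bond percolation configuration, simple random walk on the infinite
cluster scales to a non-degenerate isotropic Brownian motion. The proof uses no
heat-kernel bound, no isoperimetric or Sobolev inequality and no iteration scheme.
We dominate the corrector by a small multiple of the displacement plus a function of
the environment that has finite Dirichlet energy. We then show that any such function
is $o(\sqrt n)$ along a stationary reversible Markov chain.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and model}
Random walk on a supercritical percolation cluster becomes a martingale once each
site $x$ is moved by a suitable vector $\chi(x,\omega)$, called the corrector. The
martingale scales to Brownian motion by standard arguments, and ergodic theory shows
that $\chi$ is negligible at most sites. The difficulty in proving a quenched
invariance principle is that the walk might visit the remaining sites. In $d\ge3$ this
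has so far been handled by regularity theory on the cluster. The purpose of this paper
is to show that reversibility and the Borel--Cantelli lemma are enough.

Fix $d\ge2$ and $p>p_{\rm c}(d)$. Let $\PP$ be the law of the configuration
$\omega=(\omega_b)$ in which the nearest-neighbor edges $b$ of $\Z^d$ are independently
open ($\omega_b=1$) with probability $p$ and closed ($\omega_b=0$) otherwise. The shifts
$(\tau_x\omega)_b=\omega_{x+b}$ preserve $\PP$ and act ergodically. Almost surely there
is exactly one infinite open cluster $\CC=\CC(\omega)$; see \cite{BK}. Put
\[
\Omega_0=\{0\in\CC\},\qquad \theta=\PP(\Omega_0)>0,\qquad \PP_0=\PP(\,\cdot\mid\Omega_0),
\]
and write $\E$ and $\E_0$ for expectation under $\PP$ and $\PP_0$. The letter $e$ always
stands for one of the $2d$ unit lattice vectors, and $\omega_e$ for the state of the
edge from $0$ to $e$. The Euclidean and supremum norms are $|\cdot|$ and
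$|\cdot|_\infty$, and $c,C\in(0,\infty)$ are constants depending only on $d$ and $p$.

For $\omega\in\Omega_0$, let $P_{0,\omega}$ be the law of the Markov chain
$(X_n)_{n\ge0}$ with $X_0=0$ and
\[
P_{0,\omega}(X_{n+1}=x+e\mid X_n=x)=\frac{(\tau_x\omega)_e}{2d},
\]
which stays at $x$ with the remaining probability. Following \cite{BB}, we call this
the ``lazy'' walk. If $T_0=0$ and $T_1<T_2<\cdots$ are the times $k$ with
$X_k\ne X_{k-1}$, then $X_n'=X_{T_n}$ is the ``agile'' walk, which always steps along a
uniformly chosen open edge.

\subsection{Main results}
We reprove Theorems 1.1 and 1.2 of Berger and Biskup \cite{BB}. Define
\begin{equation}\label{interp}
\widetilde B_n(t)=\frac1{\sqrt n}\Bigl(X_{\lfloor tn\rfloor}
+(tn-\lfloor tn\rfloor)\bigl(X_{\lfloor tn\rfloor+1}-X_{\lfloor tn\rfloor}\bigr)\Bigr),
\qquad t\ge0,
\end{equation}
and define $\widetilde B_n'$ from $(X_n')$ in the same way.

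\begin{theorem}\label{main}
Let $d\ge2$ and $p>p_{\rm c}(d)$. There is a constant $D=D(d,p)\in(0,\infty)$ such that,
for $\PP_0$-almost every $\omega$ and every $T>0$, the law of $\widetilde B_n$ under
$P_{0,\omega}$ converges weakly on $C([0,T],\R^d)$ to that of an isotropic Brownian
motion $(B_t)$ with $E|B_1|^2=D$.
\end{theorem}

\begin{theorem}\label{agile}
The same holds for $\widetilde B_n'$, with a constant $D'=D'(d,p)\in(0,\infty)$ in place
of $D$.
\end{theorem}

Besides uniqueness of the infinite cluster, the proof uses the ergodic theorem, the
martingale invariance principle, and two classical estimates on the geometry of
percolation, stated in Sect.~\ref{sec:holes}. Neither estimate involves the walk, and
both are also used in \cite{BB}.

\subsection{Discussion and related work}
The annealed invariance principle goes back to Kipnis and Varadhan \cite{KV} and
De Masi, Ferrari, Goldstein and Wick \cite{DFGW}. The quenched one is due to Sidoravicius
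and Sznitman \cite{SS} for $d\ge4$, and to Berger and Biskup \cite{BB} and Mathieu and
Piatnitski \cite{MP} for all $d\ge2$. For $d\ge3$ these proofs rely on heat-kernel
estimates such as Barlow's \cite{Barlow}. Biskup and Prescott \cite{BP} reduced the input
to a diagonal heat-kernel bound and a bound on the expected displacement. Deuschel,
Nguyen and Slowik \cite{DNS}, extending \cite{ADS}, replaced the heat kernel by Moser
iteration, which they run using Barlow's isoperimetric inequalities for the cluster. As
Biskup observes in \cite[Sect.~2.1]{Bis23}, some form of elliptic regularity is common to
all the proofs in $d\ge3$. That step is absent here, together with the isoperimetry it
rests on.

Several of our ingredients are borrowed. The construction of $\chi$ by projection is
that of \cite{MP,Bis11}, and the treatment of the martingale, of non-degeneracy and of
the agile walk is standard \cite{BB,DNS}. Versions of Theorem~\ref{thm:avg} appear in
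\cite{BB,ADS,DNS}. Functions on the cluster are extended to $\Z^d$ in a related way by
Armstrong and Dario \cite{AD}, and our good sites are a variant of those in \cite{BB}.
Theorem~\ref{thm:energy} combines the Dirichlet principle with the dyadic truncation
from Maz'ya's capacitary inequality \cite{Mazya}; it is an almost-sure relative of the
maximal inequality for reversible processes in \cite{KV}. The envelope \eqref{R} is
modeled on McShane's extension formula \cite{McShane}. Ba and Mathieu \cite{BM} also
control the corrector only along the path, for diffusions in a periodic potential, but
they do so through a Sobolev inequality.

What we believe to be new is Theorem~\ref{thm:energy} and its application to an envelope
of the corrector. The method does not give the uniform sublinearity of $\chi$ proved in
\cite{BP,DNS}, and does not need it. For this reason it also applies to ergodic
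conductances under first-moment conditions only; see the Appendix.

\subsection{Outline}
Sect.~\ref{sec:cor} constructs the corrector. Sect.~\ref{sec:energy} proves that a
function of finite energy is $o(\sqrt n)$ along a reversible chain, and
Sect.~\ref{sec:avg} proves that $\chi$ is sublinear on average. These two facts are
combined in Sect.~\ref{sec:path}, as follows. Sublinearity on average singles out a
stationary set of good sites on which $\chi$ grows with slope less than $\epsilon$. Let
$R(\tau_x\omega)$ be the largest amount by which $|\chi(y,\omega)-\chi(x,\omega)|$ exceeds
$\epsilon|y-x|$ at a good site $y$. We know nothing about the tails of $R$. However, $R$
changes along an edge by at most $\epsilon$ more than $\chi$ does, so it has finite
energy. If the origin is good, this gives
$|\chi(X_n,\omega)|\le\epsilon|X_n|+o(\sqrt n)$. The main results follow in
Sect.~\ref{sec:proof}.

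\section{Corrector---construction and harmonicity}\label{sec:cor}

The material in this section is standard. We repeatedly use the following consequence
of shift invariance: if a property holds for $\PP_0$-a.e.\ configuration, then for
$\PP$-a.e.\ $\omega$ it holds for all the configurations $\tau_x\omega$ with
$x\in\CC(\omega)$.

\subsection{The environment seen from the walk}
Let $\bP$ be the joint law of $\omega\sim\PP_0$ and $X\sim P_{0,\omega}$, with
expectation $\bE$. By Fubini's theorem, a $\bP$-almost sure event is
$P_{0,\omega}$-almost sure for $\PP_0$-a.e.\ $\omega$. The process
$\eta_n=\tau_{X_n}\omega$ is a Markov chain on $\Omega_0$, with transition operator
$Qf(\omega)=E_{0,\omega}f(\eta_1)$.

\begin{lemma}\label{lem:chain}
Under $\bP$, the pairs $(X_1,\omega)$ and $(-X_1,\eta_1)$ have the same law. The chain
$(\eta_n)$ is stationary, reversible and ergodic.
\end{lemma}

\begin{proof}
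The shift $\tau_e$ maps $\Omega_0\cap\{\omega_e=1\}$ onto $\Omega_0\cap\{\omega_{-e}=1\}$.
Hence $\E_0[\omega_ef(-e,\tau_e\omega)]=\E_0[\omega_{-e}f(-e,\omega)]$ for measurable
$f\ge0$. Summing over $e$ proves the first claim, since the two pairs coincide when
$X_1=0$. Applying the map $(x,\omega)\mapsto(\omega,\tau_x\omega)$ to both pairs shows
that $(\eta_0,\eta_1)$ and $(\eta_1,\eta_0)$ have the same law. This is stationarity and
reversibility.

A stationary Markov chain is ergodic if every set $B$ with $Q\1_B=\1_B$ a.s.\ has
probability $0$ or $1$; see \cite[Sect.~5.2]{DMPS}. For such $B\subset\Omega_0$ we have
$\1_B(\eta_1)=\1_B(\eta_0)$ a.s., so $x\mapsto\1_B(\tau_x\omega)$ is a.s.\ constant on the
connected set $\CC$. Thus $B$ agrees $\PP_0$-a.s.\ with the event
$\{\tau_x\omega\in B\text{ for some }x\}$. This event is shift invariant and therefore
trivial.
\end{proof}

\subsection{Construction by projection}
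A \emph{cocycle} is a measurable function $\Phi(x,\omega)\in\R^d$, defined for
$\omega\in\Omega_0$ and $x\in\CC(\omega)$, such that $\PP_0$-a.s.
\begin{equation}\label{cocycle}
\Phi(y,\omega)-\Phi(x,\omega)=\Phi(y-x,\tau_x\omega),\qquad x,y\in\CC(\omega).
\end{equation}
In particular $\Phi(0,\omega)=0$ and $\Phi(-x,\tau_x\omega)=-\Phi(x,\omega)$. Let $\HH$ be
the space of cocycles, up to a.s.\ equality, for which
\[
\|\Phi\|^2=\bE|\Phi(X_1,\omega)|^2
=\frac1{2d}\sum_e\E_0\bigl[\omega_e|\Phi(e,\omega)|^2\bigr]<\infty .
\]
By \eqref{cocycle}, a cocycle is determined by its values on the open edges at the
origin. A Cauchy sequence in $\HH$ has a subsequence that converges a.s.\ on those edges,
hence on all of $\CC$, and the limit is again a cocycle. So $\HH$ is a Hilbert space. It
contains the position field $(x,\omega)\mapsto x$ and the \emph{gradients}
$\nabla f(x,\omega)=f(\tau_x\omega)-f(\omega)$ of bounded measurable
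$f\colon\Omega_0\to\R^d$.

\begin{theorem}\label{thm:cor}
There is $\chi\in\HH$ such that, with $\varphi(x,\omega)=x+\chi(x,\omega)$:
\begin{enumerate}
\item (Approximation) $\chi$ is a limit of gradients in $\HH$.
\item (Harmonicity) $E_{0,\omega}\varphi(X_1,\omega)=0$ for $\PP_0$-a.e.\ $\omega$.
\item (Isotropy) The matrix
$\Sigma=\bE[\varphi(X_1,\omega)\varphi(X_1,\omega)^{\mathsf T}]$ is $D/d$ times the
identity, where $D=\|\varphi\|^2<\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $-\chi$ be the orthogonal projection of the position field onto the closure of the
space of gradients. Then (1) holds and $\varphi$ is orthogonal to every $\nabla f$. By
Lemma~\ref{lem:chain} and $\varphi(-X_1,\eta_1)=-\varphi(X_1,\omega)$,
\[
0=\bE\bigl[\varphi(X_1,\omega)\cdot(f(\eta_1)-f(\omega))\bigr]
=-2\,\bE\bigl[\varphi(X_1,\omega)\cdot f(\omega)\bigr].
\]
As $f$ is arbitrary, (2) follows.

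Let $S$ be a signed permutation of the coordinates, acting also on configurations. The
map $\Phi\mapsto S^{-1}\Phi(S\,\cdot,S\,\cdot)$ is unitary on $\HH$, preserves the space of
gradients and fixes the position field. It therefore fixes $\varphi$, which gives
$S\Sigma S^{\mathsf T}=\Sigma$. This holds for all $S$, so $\Sigma$ is a multiple of the
identity. Its trace is $D$.
\end{proof}

\section{Functions of finite energy}\label{sec:energy}

\subsection{Statement}
In this section $(\eta_n)_{n\ge0}$ may be any stationary reversible Markov chain on a
measurable space, with law $\bP$ and transition operator $Q$.

\begin{theorem}\label{thm:energy}
Let $R$ be a measurable function with values in $[0,\infty)$ such that
$\bE\,|R(\eta_1)-R(\eta_0)|^2<\infty$. Then $R(\eta_n)/\sqrt n\to0$ almost surely.
\end{theorem}

If $R$ were square integrable, this would be immediate from the Borel--Cantelli lemma.
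The point is that no integrability of $R$ itself is assumed.

\subsection{Proof}
For bounded measurable $f$ and $g$, reversibility gives
\[
\EE(f,g):=\tfrac12\,\bE\bigl[(f(\eta_1)-f(\eta_0))(g(\eta_1)-g(\eta_0))\bigr]
=\bE\bigl[f(\eta_0)\,(g-Qg)(\eta_0)\bigr].
\]
Given disjoint measurable sets $A$ and $B$, say that a \emph{crossing} from $B$ to $A$
starts at time $k$ if $\eta_k\in B$ and the chain then visits $A$ before any return to
$B$. By stationarity, the probability $q$ of this event does not depend on $k$. We need
the following form of the Dirichlet principle.

\begin{lemma}\label{lem:dir}
If $h$ is bounded and measurable, with $h=1$ on $A$ and $h=0$ on $B$, then
$q\le\EE(h,h)$.
\end{lemma}

\begin{proof}
Let $u$ be the probability of visiting $A$ before $B$, time zero included, as a function
of the starting point. Then $u=1$ on $A$, $u=0$ on $B$, and $u=Qu$ elsewhere. Hence
\[
\EE(h,u)=\EE(h-1,u)=\bE\bigl[(h-1)(\eta_0)\,(u-Qu)(\eta_0)\bigr]
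=\bE\bigl[\1_B(\eta_0)\,Qu(\eta_0)\bigr]=q.
\]
The same computation with $u$ in place of $h$ gives $\EE(u,u)=q$. By the Cauchy--Schwarz
inequality, $q^2\le q\,\EE(h,h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
For $j\ge0$, let $q_j$ be the probability that a crossing from $\{R\le2^j\}$ to
$\{R\ge2^{j+1}\}$ starts at time zero. Put $R_j=\min\{(R-2^j)^+,2^j\}$. The number
$|R_j(\eta_1)-R_j(\eta_0)|$ is the length of the part of $[2^j,2^{j+1}]$ that lies between
$R(\eta_0)$ and $R(\eta_1)$. These lengths add up to at most $|R(\eta_1)-R(\eta_0)|$, so
their squares add up to at most its square. Lemma~\ref{lem:dir} with $h=2^{-j}R_j$ now
gives
\[
\sum_{j\ge0}4^jq_j\le\sum_{j\ge0}\EE(R_j,R_j)
\le\tfrac12\,\bE\,|R(\eta_1)-R(\eta_0)|^2<\infty .
\]

Fix an integer $L\ge1$. The probability that a crossing at level $j$ starts before time
$L4^j$ is at most $L4^jq_j$, which is summable in $j$. So, almost surely, for all large
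$j$ there is no such crossing, and also $R(\eta_0)\le2^j$. For these $j$ we have
$R(\eta_n)<2^{j+1}$ for all $n\le L4^j$, since otherwise the last visit to $\{R\le2^j\}$
before time $n$ would start a crossing. Choosing $j$ with $L4^{j-1}<n\le L4^j$, we get
$R(\eta_n)\le4\sqrt{n/L}$ for all large $n$. Now let $L\to\infty$.
\end{proof}

\section{Sublinearity on average}\label{sec:avg}

For $x\in\Z^d$, let $[x]=[x]_\omega$ be the site of $\CC(\omega)$ nearest to $x$ in the
supremum norm, with ties broken lexicographically. Then
$[x+z]_\omega=x+[z]_{\tau_x\omega}$. For $n\ge1$ and a cocycle $\Phi$, put
\[
\Lambda_n=[-n,n)^d\cap\Z^d,\qquad
\av{\Phi}_n(\omega)=\frac1{|\Lambda_n|}\sum_{z\in\Lambda_n}\bigl|\Phi([z],\omega)\bigr| .
\]

\begin{theorem}\label{thm:avg}
For $\PP_0$-almost every $\omega$, $\av{\chi}_n(\omega)/n\to0$ as $n\to\infty$.
\end{theorem}

\subsection{Percolation input}\label{sec:holes}
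We quote two estimates, valid for all $d\ge2$ and $p>p_{\rm c}(d)$. The first is
\cite[Theorems 8.18 and 8.21]{Grimmett}:
\begin{equation}\label{finite}
\PP\bigl(\text{the cluster of $0$ is finite and contains a site $x$ with }|x|_\infty=m\bigr)
\le Ce^{-cm}.
\end{equation}
The second is Theorem 1.1 of Antal and Pisztora \cite{AP}. There is
$\rho=\rho(d,p)<\infty$ such that the graph distance $\mathrm d_\omega$ along open edges
satisfies
\begin{equation}\label{chem}
\PP\bigl(\rho|x|_\infty<\mathrm d_\omega(0,x)<\infty\bigr)\le Ce^{-c|x|_\infty},
\qquad x\in\Z^d.
\end{equation}
They are used only in the next lemma.

\begin{lemma}\label{lem:holes}
Let $\ell(\omega)$ be the least integer $r$ such that the sites $[z]$ with
$|z|_\infty\le1$ lie in $[-r,r]^d$ and are joined to one another by open paths inside this
box. Then $\PP(\ell\ge r)\le Ce^{-c\sqrt r}$.
\end{lemma}

\begin{proof}
Fix $m\ge1$ and consider the $m$ sites $(3jm,0,\dots,0)$, $1\le j\le m$. The boxes of
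radius $m$ around them are disjoint. So these sites are joined to the boundaries of their
boxes independently, each with probability at least $\theta$. By \eqref{finite}, one of
them lies in $\CC$ except on an event of probability at most $(1-\theta)^m+Cme^{-cm}$.

In that case all the sites $[z]$ with $|z|_\infty\le1$ lie in $[-n,n]^d$, where
$n=3m^2+2$. Being infinite and connected, $\CC$ also contains a site $w$ with
$|w|_\infty=2n$. By \eqref{chem}, except on an event of probability $Cn^{2d}e^{-cn}$, every
connected pair $x,x'$ with $|x|_\infty\le n$ and $|x'|_\infty=2n$ is joined by an open path
of length at most $3\rho n$. Joining each $[z]$ to $w$, we obtain
$\PP(\ell>(2+3\rho)n)\le Ce^{-cm}$, and the claim follows.
\end{proof}

\subsection{Averaging over boxes}
We use the spatial ergodic theorem \cite[Chap.~6]{Krengel}: if $F\in L^1(\PP)$, then the
average of $F(\tau_x\omega)$ over $x\in\Lambda_n$ tends to $\E F$ almost surely.

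\begin{proof}[Proof of Theorem~\ref{thm:avg}]
It suffices to show that, for every $\Phi\in\HH$,
\begin{equation}\label{avgbound}
\limsup_{n\to\infty}\frac{\av{\Phi}_n}n\le C\|\Phi\|,\qquad\PP_0\text{-a.s.}
\end{equation}
Indeed, $\av{\chi}_n\le\av{\chi-\nabla f}_n+2\sup|f|$ for bounded $f$, and
$\|\chi-\nabla f\|$ can be made arbitrarily small by Theorem~\ref{thm:cor}(1).

For $\PP$-a.e.\ $\omega$, not necessarily in $\Omega_0$, define
\[
F(\omega)=\max_{|z|_\infty\le1}\bigl|\Phi([z]-[0],\tau_{[0]}\omega)\bigr|,\qquad
g(\omega)=\1_{\Omega_0}(\omega)\sum_e\omega_e|\Phi(e,\omega)| .
\]
Summing the increments of $\Phi$ along a self-avoiding open path from $[0]$ to $[z]$ in
$[-\ell,\ell]^d$ gives $F\le\sum_x\1_{\{\ell\ge|x|_\infty\}}\,g\circ\tau_x$. Since
$\E g^2\le(2d)^2\|\Phi\|^2$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:holes} yield
\begin{equation}\label{EF}
\E F\le2d\,\|\Phi\|\sum_{x\in\Z^d}\PP(\ell\ge|x|_\infty)^{1/2}\le C\|\Phi\|.
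\end{equation}
Moreover, by \eqref{cocycle}, for $\PP_0$-a.e.\ $\omega$,
\[
\bigl|\Phi([x+z],\omega)-\Phi([x],\omega)\bigr|\le F(\tau_x\omega),
\qquad x\in\Z^d,\ |z|_\infty\le1 .
\]

Let $U$ be uniform on $[-1,1)^d$ and let $Z_k=\lfloor kU\rfloor$, coordinatewise. Then
$Z_0=0$, $|Z_{k+1}-Z_k|_\infty\le1$, and $Z_k$ is uniform on $\Lambda_k$ for $k\ge1$. Hence
$|\Phi([Z_n],\omega)|\le\sum_{k<n}F(\tau_{Z_k}\omega)$, and averaging over $U$ gives
\[
\av{\Phi}_n(\omega)\le F(\omega)
+\sum_{k=1}^{n-1}\frac1{|\Lambda_k|}\sum_{x\in\Lambda_k}F(\tau_x\omega).
\]
The $k$-th term tends to $\E F$ almost surely, so \eqref{avgbound} follows from \eqref{EF}.
\end{proof}

\section{Sublinearity along the path}\label{sec:path}

We now return to the walk. The following estimate takes the place of regularity theory.

\begin{theorem}\label{thm:path}
For every $\epsilon>0$, $\bP$-almost surely,
\[
\frac1{\sqrt n}\bigl(|\chi(X_n,\omega)|-\epsilon|X_n|\bigr)^+
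\underset{n\to\infty}\longrightarrow0 .
\]
\end{theorem}

\begin{proof}
Fix an integer $K$. Call a site $y\in\CC(\omega)$ \emph{good} if
$\av{\chi}_n(\tau_y\omega)\le K+\frac12\epsilon n$ for all $n\ge1$, and let
$\GG_K(\omega)$ be the set of good sites. With $\sup\emptyset=0$, define
\begin{equation}\label{R}
R(\omega)=\sup_{y\in\GG_K(\omega)}\bigl(|\chi(y,\omega)|-\epsilon|y|\bigr)^+ .
\end{equation}
Since $\GG_K(\tau_x\omega)=\GG_K(\omega)-x$, the identity \eqref{cocycle} gives
\begin{equation}\label{Rx}
R(\tau_x\omega)=\sup_{y\in\GG_K(\omega)}
\bigl(|\chi(y,\omega)-\chi(x,\omega)|-\epsilon|y-x|\bigr)^+,\qquad x\in\CC(\omega).
\end{equation}

\emph{Step 1: $R$ is almost surely finite.}
Let $y\ne0$ be good and put $n=|y|_\infty$. Average the inequality
\[
|\chi(y,\omega)|\le|\chi([y+z],\omega)-\chi(y,\omega)|+|\chi([y+z],\omega)|
\]
over $z\in\Lambda_n$. The first term on the right averages to $\av{\chi}_n(\tau_y\omega)$.
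Since $y+\Lambda_n\subset\Lambda_{2n}$, we get
\[
|\chi(y,\omega)|\le K+\tfrac12\epsilon|y|+2^d\av{\chi}_{2n}(\omega).
\]
The last term is $o(|y|)$ by Theorem~\ref{thm:avg}. So only finitely many terms in
\eqref{R} are non-zero. We redefine $R$ to be zero on the null set where it is infinite.

\emph{Step 2: $R$ has finite energy.}
Comparing \eqref{R} and \eqref{Rx} term by term, we find that almost surely
\[
|R(\eta_1)-R(\eta_0)|\le|\chi(X_1,\omega)|+\epsilon .
\]
The right-hand side is square integrable because $\chi\in\HH$. By Lemma~\ref{lem:chain}
and Theorem~\ref{thm:energy}, $R(\eta_n)=o(\sqrt n)$ almost surely.

\emph{Step 3: Conclusion.}
If the origin is good, we may take $y=0$ and $x=X_n$ in \eqref{Rx}, which gives
\[
\bigl(|\chi(X_n,\omega)|-\epsilon|X_n|\bigr)^+\le R(\eta_n)=o(\sqrt n).
\]
The claim therefore holds a.s.\ on $\{0\in\GG_K\}$. By Theorem~\ref{thm:avg}, the union of
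these events over $K$ has full $\PP_0$-measure.
\end{proof}

\section{Proof of main results}\label{sec:proof}

\subsection{Convergence of the martingale}\label{sec:mart}
Put $M_n=\varphi(X_n,\omega)$, $\xi_k=M_{k+1}-M_k$ and $\FF_k=\sigma(X_0,\dots,X_k)$. Let
$\widehat B_n$ be given by \eqref{interp} with $M$ in place of $X$.

\begin{lemma}\label{lem:mart}
The constant $D$ of Theorem~\ref{thm:cor} is positive. For $\PP_0$-a.e.\ $\omega$ and every
$T>0$, the law of $\widehat B_n$ under $P_{0,\omega}$ converges weakly on $C([0,T],\R^d)$
to that of Brownian motion with covariance matrix $\Sigma$.
\end{lemma}

\begin{proof}
If $D=0$, then $\chi(x,\omega)=-x$ on $\CC$ almost surely. The cluster has density
$\theta$, while the sites with $|z|_\infty<\delta n$ make up a fraction $\delta^d+o(1)$ of
$\Lambda_n$. So $\liminf_n\av{\chi}_n/n\ge\delta(\theta-\delta^d)$. This is positive for
small $\delta$, contradicting Theorem~\ref{thm:avg}.

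By \eqref{cocycle}, $\xi_k=\varphi(X_{k+1}-X_k,\eta_k)$. Given $\FF_k$, this is distributed
as the first increment of $M$ in the environment $\eta_k$. By Theorem~\ref{thm:cor}(2),
$(M_n)$ is thus a $P_{0,\omega}$-martingale for $\PP_0$-a.e.\ $\omega$. It is square
integrable since each $M_n$ takes finitely many values. The martingale invariance
principle \cite[Sect.~3]{Helland} gives the asserted convergence provided that,
$P_{0,\omega}$-a.s.\ and for every $\delta>0$,
\[
\frac1n\sum_{k<n}E_{0,\omega}\bigl(\xi_k\xi_k^{\mathsf T}\bigm|\FF_k\bigr)\to\Sigma,
\qquad
\frac1n\sum_{k<n}E_{0,\omega}\bigl(|\xi_k|^2\1_{\{|\xi_k|>\delta\sqrt n\}}\bigm|\FF_k\bigr)\to0 .
\]
The summands in the first sum are the values of an integrable function at $\eta_k$, so the
first limit follows from Lemma~\ref{lem:chain} and Birkhoff's theorem. In the second sum,
replace $\delta\sqrt n$ by a fixed integer $L$. The same reasoning bounds the upper limit
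by $\bE[|\xi_0|^2\1_{\{|\xi_0|>L\}}]$, which tends to zero as $L\to\infty$.
\end{proof}

\subsection{Removing the corrector}\label{sec:remove}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\omega$ for which Lemma~\ref{lem:mart} holds and the conclusion of
Theorem~\ref{thm:path} holds $P_{0,\omega}$-a.s.\ for all rational $\epsilon\in(0,\frac12)$.
For such $\epsilon$, put $r_k=(|\chi(X_k,\omega)|-\epsilon|X_k|)^+$. Since
$|X_k|\le|M_k|+|\chi(X_k,\omega)|$, we have $|\chi(X_k,\omega)|\le2\epsilon|M_k|+2r_k$.
Therefore
\[
\sup_{t\le T}\bigl|\widetilde B_n(t)-\widehat B_n(t)\bigr|
\le\max_{k\le Tn+1}\frac{|\chi(X_k,\omega)|}{\sqrt n}
\le2\epsilon\sup_{t\le T+1}|\widehat B_n(t)|+2\max_{k\le Tn+1}\frac{r_k}{\sqrt n}.
\]
The last term tends to zero almost surely, because $r_k=o(\sqrt k)$. The variables
$\sup_{t\le T+1}|\widehat B_n(t)|$ are tight by Lemma~\ref{lem:mart}. As $\epsilon$ is
arbitrarily small, the left-hand side tends to zero in $P_{0,\omega}$-probability. So
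$\widetilde B_n$ has the same limit as $\widehat B_n$, and this limit is isotropic with
$E|B_1|^2=D$ by Theorem~\ref{thm:cor}(3).
\end{proof}

\subsection{The ``agile'' walk}

\begin{proof}[Proof of Theorem~\ref{agile}]
Let $v(\omega)=\frac1{2d}\sum_e\omega_e$ and $\Theta=1/\E_0v\in[1,2d]$. Let $N_n$ be the
number of moves made by $X$ up to time $n$. Then $N_n-\sum_{k<n}v(\eta_k)$ is a martingale
with bounded increments, and so is $o(n)$ almost surely. Birkhoff's theorem gives
$N_n/n\to1/\Theta$. Since $N_{T_k}=k$, we get $T_k/k\to\Theta$, and hence
\[
\sup_{t\le T}\bigl|T_{\lfloor tn\rfloor}/n-\Theta t\bigr|\to0\qquad\text{almost surely.}
\]
Now $|\widetilde B_n'(t)-\widetilde B_n(T_{\lfloor tn\rfloor}/n)|\le n^{-1/2}$, and
$(\widetilde B_n)$ is tight in $C([0,\Theta T+1],\R^d)$ by Theorem~\ref{main}. It follows
that $\sup_{t\le T}|\widetilde B_n'(t)-\widetilde B_n(\Theta t)|\to0$ in
$P_{0,\omega}$-probability. The limit of $\widetilde B_n'$ is therefore $(B_{\Theta t})$,
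and $D'=\Theta D$.
\end{proof}

\appendix

\section{Conductances with first moments}

This appendix is not needed for the main results. It records what the same proof gives for
general ergodic conductances.

\begin{theorem}\label{thm:rcm}
Let $d\ge2$, and let $\PP$ be a shift-invariant ergodic law of conductances
$\omega_b\in(0,\infty)$ on the edges of $\Z^d$, with $\E\,\omega_b<\infty$ and
$\E\,\omega_b^{-1}<\infty$ for every $b$. Let $(X_n)$ start at $0$ and step from $x$ to
$x+e$ with probability proportional to $(\tau_x\omega)_e$. Then, for $\PP$-a.e.\ $\omega$,
$\widetilde B_n$ converges in law to a Brownian motion with a deterministic non-degenerate
covariance matrix.
\end{theorem}

For $d=2$ this is due to Biskup \cite{Bis11}. For $d\ge3$ it is listed as open in
\cite{DNS}. The best result we know of, by Bella and Sch\"affner \cite{BS}, requires
$\omega_b\in L^r$ and $\omega_b^{-1}\in L^s$ with $1/r+1/s<2/(d-1)$, a condition that is
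essentially sharp for uniform sublinearity of the corrector \cite{BCKW}.

\begin{proof}
Let $\Omega_0$ be the whole configuration space, so that $\CC=\Z^d$, $[x]=x$ and $\ell=1$.
With $\pi(\omega)=\sum_e\omega_e$, take
$\PP_0(\mathrm d\omega)=\pi(\omega)\PP(\mathrm d\omega)/\E\pi$, which is equivalent to
$\PP$. Shift invariance gives
$\E[\omega_ef(-e,\tau_e\omega)]=\E[\omega_{-e}f(-e,\omega)]$. So Lemma~\ref{lem:chain} and
parts (1) and (2) of Theorem~\ref{thm:cor} hold with the same proofs, where now
\[
\|\Phi\|^2=\bE|\Phi(X_1,\omega)|^2
=\frac1{\E\pi}\sum_e\E\bigl[\omega_e|\Phi(e,\omega)|^2\bigr].
\]
In the proof of Theorem~\ref{thm:avg}, only \eqref{EF} needs a new justification. Take
$g(\omega)=\sum_e|\Phi(e,\omega)|$. Then $F\le\sum_{|x|_\infty\le1}g\circ\tau_x$, and the
Cauchy--Schwarz inequality gives
\[
\E F\le3^d\,\E g\le3^d\Bigl(\E\pi\sum_e\E\,\omega_e^{-1}\Bigr)^{1/2}\|\Phi\|.
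\]
Sect.~\ref{sec:path} and the convergence arguments of Sects.~\ref{sec:mart} and
\ref{sec:remove} now apply without change, with limiting covariance
$\Sigma=\bE[\varphi(X_1,\omega)\varphi(X_1,\omega)^{\mathsf T}]$. Finally, if
$a\cdot\Sigma a=0$, then $a\cdot\chi(x,\omega)=-a\cdot x$ for all $x$ almost surely. Since
$\av{\chi}_n=o(n)$, this forces $a=0$.
\end{proof}

\end{document}
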